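\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sS}{\mathsf S}
\newcommand{\HH}{\mathrm H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The sharp form of Ulyanov's problem]{Maximal inequalities, rearranged Fourier series and the sharp form of Ulyanov's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much the uniform convergence of Fourier series improves when the order of summation may depend on the function. We first construct a trigonometric polynomial of degree less than $N$, bounded by one, for which every ordering of the terms has a partial sum of norm at least $c\log\log N$. This matches the upper bound of Konyagin. We then prove that all functions with modulus of continuity $O(\omega)$ have a uniformly convergent rearranged Fourier series if and only if $\omega(\delta)\log\log(1/\delta)\to0$. When this condition fails, the class contains a function for which every rearrangement diverges outside a meager set.
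\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The convergence of an expansion depends on the order in which its terms are added, and it is often useful to adapt this order to the vector being expanded. The best known rule of this kind is the greedy algorithm, which takes the largest coefficients first. Bern\'a, Freeman, Oikhberg and Taylor \cite{BFOT} showed that, in a Banach lattice, order convergence of this algorithm amounts to a maximal inequality. For the trigonometric system the inequality fails. K\"orner \cite{Kor} found a function in $L_2$ whose greedy sums diverge almost everywhere, and Nielsen \cite{Nie} has obtained continuous examples on all infinite compact abelian groups.
\medskip

One may then ask whether a better rule exists. In $L_2$ it does: by Garsia's theorem \cite{Gar}, the terms of any orthogonal series can be permuted so that the maximal partial sum is controlled in $L_2$. Lewko \cite{Lew} recently proved that the permutation must in general depend on the coefficients, and that Bourgain's bound \cite{Bou} for a fixed permutation is optimal.
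\medskip

Here we treat the same question in the lattice $C(\T)$ of real continuous functions on $\T=\mathbb R/\Z$. Put $e(t)=e^{2\pi it}$, and write the Fourier series of $f$ as $\sum_{k\ge0}A_k$, where $A_0=\hat f(0)$ and $A_k(t)=\hat f(k)e(kt)+\hat f(-k)e(-kt)$. A \emph{rearrangement} is a series $\sum_kA_{\sigma(k)}$ with $\sigma$ a permutation. Let $\omega_f$ be the modulus of continuity of $f$. For a continuous, nondecreasing, subadditive function $\omega$ with $\omega(0)=0$, let $H^\omega$ be the class of $f\in C(\T)$ with $\omega_f=O(\omega)$.
\medskip

In the natural order, all Fourier series of functions in $H^\omega$ converge uniformly exactly when the Dini--Lipschitz condition $\omega(\delta)\log(1/\delta)\to0$ holds \cite{Zyg}. In 1964 Ulyanov \cite{Ul} asked whether every continuous function has a uniformly convergent rearrangement. R\'ev\'esz \cite{Rev} showed that one can always make a subsequence of the partial sums converge uniformly, and Konyagin \cite{Kon03} gave a positive answer for coefficients of decreasing modulus. An operator theoretic approach is developed in \cite{HHP}. The result closest to ours is the following.

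\begin{theorem}[Konyagin \cite{Kon08}]\label{konyagin}
If $f\in C(\T)$ and $\omega_f(\delta)\log\log(1/\delta)\to0$ as $\delta\to0$, then some rearrangement of the Fourier series of $f$ converges uniformly to $f$.
\end{theorem}

Our main result shows that this condition is the exact analogue of the Dini--Lipschitz condition, even for much weaker modes of convergence.

\begin{theorem}\label{main}
For a modulus of continuity $\omega$, the following are equivalent.
\begin{enumerate}
\item $\omega(\delta)\log\log(1/\delta)\to0$ as $\delta\to0$;
\item Every $f\in H^\omega$ has a uniformly convergent rearrangement;
\item Every $f\in H^\omega$ has a rearrangement which order converges in $C(\T)$;
\item Every $f\in H^\omega$ has a rearrangement which converges at every point;
\item Every $f\in H^\omega$ has a rearrangement which converges on a nonmeager set.
\end{enumerate}
\end{theorem}

Thus Ulyanov's question has a negative answer already for functions with $\omega_f(\delta)=O(1/\log\log(1/\delta))$, and this is the precise threshold. The counterexamples remain valid if the exponentials $\hat f(k)e(kt)$, $k\in\Z$, are permuted individually.
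\medskip

Behind Theorem~\ref{main} is a sharp maximal inequality. Let $\rho(N)$ be the least constant such that the terms of every polynomial $T(t)=\sum_{k=0}^{N-1}c_ke(kt)$ can be ordered with all partial sums of uniform norm at most $\rho(N)\|T\|_\infty$.

\begin{theorem}\label{finite}
There are absolute constants $c,C>0$ such that
\[
c\log\log N\le\rho(N)\le C\log\log N\qquad(N\ge3).
\]
\end{theorem}

The upper bound is Konyagin's, and the new assertion is the lower bound. When the ordering is given first, a polynomial with a large partial sum is supplied by theorems of Olevskii \cite{Ole} and Bochkarev \cite{Boc}. The coefficients are also chosen after the ordering in \cite{Lew}. In our problem the ordering is chosen last, and the main task is to prevent it from reacting to the polynomial.

\subsection{Outline of the paper}
Section~\ref{background} collects standard facts and a truncated form of Bochkarev's inequality. In Section~\ref{construction} we define the polynomial. Its spectrum is a union of long arithmetic progressions, called \emph{rows}, whose differences involve distinct large primes. Its main term is a random patchwork of test functions, which live on short progressions, called \emph{lines}, that cross the rows. To this we add a small random term in each row.
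\medskip

Section~\ref{orderings} contains the proof of the lower bound. We first show that, up to controlled errors, there are few bounded functions with this spectrum. The small random term then forces every set of frequencies with a bounded sum to be close to a multiplier with a sparse kernel. Such multipliers are too simple to adapt to the tests, so they must have bounded norm on a typical line. There Bochkarev's inequality produces the logarithm of the length of the line. The length is a fixed power of $\log N$, which gives the sharp order. In Section~\ref{gluing} we deduce Theorem~\ref{main}.

\section{Background}\label{background}

We write $a\lesssim b$ if $a\le Cb$ with $C$ absolute. Unless another measure is specified, averages and $L_p$-norms on a finite set refer to the uniform probability measure. Finite abelian groups are identified with their duals, and $\chi_\gamma$ is the character with frequency $\gamma$. For a function $\mu$ of the frequency, $\mu[F]$ denotes the function with Fourier coefficients $\mu\hat F$.
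\medskip

A sequence $(S_n)$ \emph{order converges} to $f$ in $C(\T)$ if there is a decreasing net $(g_\alpha)$ with lattice infimum $0$ such that, for each $\alpha$, $|S_n-f|\le g_\alpha$ for all large $n$. Uniform convergence implies order convergence. Order convergence implies pointwise convergence outside a meager set, since each set $\{t:\inf_\alpha g_\alpha(t)\ge1/j\}$ is closed and has empty interior.
\medskip

For odd $n=2s-1$, the Fej\'er kernel $\mathcal F_n(t)=\sum_{|c|<s}(1-|c|/s)e(ct)$ satisfies
\begin{equation}\label{fejer}
\mathcal F_n\ge0,\qquad \frac1n\sum_{b=0}^{n-1}\mathcal F_n(t-b/n)=1 .
\end{equation}

We use the following standard facts; see \cite{Led} for (P1) and (P2).
\begin{itemize}
\item[(P1)] If $\eps$ is uniform on a cube $[-1,1]^I$ and $\phi$ is real and $1$-Lipschitz for the Euclidean norm, then $\PP(|\phi(\eps)-\E\phi|\ge t)\le2e^{-t^2/2}$. (This measure is a $1$-Lipschitz image of the Gaussian measure.) We also have Khintchine's inequality $\E|\sum c_i\eps_i|\gtrsim(\sum|c_i|^2)^{1/2}$.
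\item[(P2)] If a function $\phi$ of $n$ independent variables changes by at most $s$ when one variable is changed, then $\PP(\phi\le\E\phi-t)\le\exp(-2t^2/(ns^2))$.
\item[(P3)] Let $X$ be a sum of independent symmetric complex random variables of modulus at most $s\le1$, with $1/3\le\E|X|^2\le1$. Then $\E e^{|X|}\lesssim1$ and, by the Berry--Esseen theorem, $\PP(|X|\le t)\lesssim t+s$.
\item[(P4)] Let $\HH$ denote Shannon entropy. For finitely valued random variables, $\sum_i\HH(X_i)-\HH(X_1,\dots,X_n)$ is the relative entropy of the joint law with respect to the product of the marginals. It is at most $\sum_i\big(\HH(X_i)-\HH(X_i\mid X_j,\ j\ne i)\big)$. It is at least the product measure of any set to which the joint law gives no mass.
\end{itemize}

Fix an integer $m\ge2$. For a function $\mu$ on a finite abelian group, put $\check\mu(x)=\E_\gamma\mu(\gamma)\chi_\gamma(x)$ and
\[
\Phi(\mu)=\sum_x\min\big(|\check\mu(x)|,\ m|\check\mu(x)|^2\big).
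\]
This is a version of the multiplier norm $\sum_x|\check\mu(x)|$ which tolerates small errors in $L_2$:
\begin{equation}\label{Phi}
\Phi(\mu)\le m\|\mu\|_2^2,\qquad\Phi(\mu+\mu')\le4\Phi(\mu)+4\Phi(\mu').
\end{equation}
The next lemma adapts Bochkarev's averaging method \cite{Boc} to $\Phi$.

\begin{lemma}\label{bochkarev}
Let $0=\mu_0\le\mu_1\le\dots\le\mu_m$ be functions on a finite abelian group with $\E(\mu_j-\mu_{j-1})\le3/m$ for each $j$. Then
\[
\log m\sum_{j=1}^m\|\mu_j-\mu_{j-1}\|_2^2\lesssim\Phi(\mu_m)+\frac1m\sum_{j=1}^m\Phi(\mu_j).
\]
\end{lemma}

\begin{proof}
Let $V$ be the sum on the left. Put $\mu_j=0$ for $j<0$ and $\mu_j=\mu_m$ for $j>m$. The increments are nonnegative, so for $1\le k\le m$ we have $\sum_{j=1-k}^{m-1}\|\mu_{j+k}-\mu_j\|_2^2\ge kV$. Moreover,
\[
|\check\mu_{j+k}-\check\mu_j|\le\min\big(3k/m,\ |\check\mu_j|+|\check\mu_{j+k}|\big).
\]
By Parseval's identity, $kV\lesssim\sum_{j=1}^{2m}\sum_x\min(k/m,|\check\mu_j(x)|)^2$. Divide by $k^2$, sum over $k\le m$, and use the bound $\sum_{k\ge1}\min(1/m,t/k)^2\lesssim m^{-1}\min(t,mt^2)$.
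\end{proof}

\section{A polynomial built from rows and lines}\label{construction}

In this section and the next, $m$ exceeds a large absolute constant. The exponents below are chosen for convenience.

\subsection{Rows and lines}
Put
\[
L=2m^4-1,\qquad R=L^{10},\qquad D=R^8 .
\]
Choose a prime $q\in[R^{120},2R^{120}]$, let $Q=q^{6q^2}$, and choose distinct primes $p_j\in[Q,2Q]$ for $j\in\Z_q$. Set
\[
\Gamma_0=\Z_q\times\prod_{j\in\Z_q}\Z_{p_j},\qquad P_0=|\Gamma_0|^{6LqD},\qquad\Gamma=\Gamma_0\times\Z_P,
\]
where $P\in[P_0,2P_0]$ is prime. The group $\Gamma$ is cyclic, and its order $N$ is odd and satisfies
\begin{equation}\label{size}
\log N\le q^5\le m^{25000}.
\end{equation}

We write frequencies in $\Gamma$ as $(u,k,\xi)$, with $u\in\Z_q$, $k=(k_j)$ and $\xi\in\Z_P$. The corresponding space variables are $(z,x,y)$. Let
\[
\Lambda_0=\{(u,k)\in\Gamma_0:k_u=0\},\qquad\Lambda=\Lambda_0\times\Z_P.
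\]
The points of either set with first coordinate $u$ form \emph{row} $u$. Let $\pi_0$ and $\pi$ be the probability measures on $\Lambda_0$ and $\Lambda$ given by choosing a row uniformly and then a uniform point in it. Norms of functions on $\Lambda$ refer to $\pi$. Every atom of $\pi$ has mass between $1/(2|\Lambda|)$ and $2/|\Lambda|$.
\medskip

Let $\mathcal C=\{c\in\Z:|c|<m^4\}$, a set of $L$ representatives for $\Z_L$. A \emph{line} is a map $\lambda(c)=\kappa+cd$ from $\mathcal C$ into $\Lambda_0$, whose \emph{direction} $d=(d_*,(d_j))\in\Gamma_0$ has $d_*\ne0$. If $\kappa=(u,k)$, the line meets the $L$ distinct rows in $J(\lambda)=\{u+cd_*:c\in\mathcal C\}$. The requirement that it lie in $\Lambda_0$ says exactly that
\begin{equation}\label{constraint}
k_j=-cd_j\qquad\text{when }j=u+cd_*,\ c\in\mathcal C .
\end{equation}

To choose a \emph{random line with direction $d$}, take $u$ uniform, impose \eqref{constraint}, and take the coordinates $k_j$, $j\notin J(\lambda)$, independent and uniform. For a \emph{random line}, first choose $d$ uniformly subject to $d_*\ne0$. Random lines sample $\Lambda_0$ almost as well as independent points do.

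\begin{lemma}\label{sampler}
Let $\lambda$ be a random line.
\begin{enumerate}
\item Each point $\lambda(c)$ has law $\pi_0$.
\item For every $\phi:\Lambda_0\to[0,1]$, the variance of $\frac1L\sum_c\phi(\lambda(c))$ is at most $2/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $u$ and $d_*$. Coordinate $j$ of $\lambda(c)$ is $(c-c')d_j$ if $j=u+c'd_*$, and is $k_j+cd_j$ if $j\notin J=J(\lambda)$. Since $L<p_j$, the point $\lambda(c)$ is uniform on row $u+cd_*$. This row is itself uniformly distributed, which proves (i).
\medskip

Now let $c\ne c'$. Given $u$ and $d_*$, the coordinates of $\lambda(c)$ and $\lambda(c')$ outside $J$ are all independent and uniform, and are independent of the coordinates in $J$. Let $\phi^J$ be the average of $\phi$, within each row, over the coordinates outside $J$. Then
\[
\E\,\phi(\lambda(c))\phi(\lambda(c'))=\E\,\phi^J(\lambda(c))\phi^J(\lambda(c')).
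\]
Let $u_1,u_2$ be the rows of the two points, and let $\bar\phi(u)$ be the mean of $\phi$ on row $u$. Given $u_1$, each $j\ne u_1$ belongs to $J$ with probability at most $L/q$. A nonconstant character of that row therefore survives the averaging with probability at most $L/q$. By Parseval's identity,
\[
\E|\phi^J(\lambda(c))-\bar\phi(u_1)|^2\le L/q,
\]
and the same holds for $c'$ and $u_2$. The pair $(u_1,u_2)$ is uniform among pairs of distinct rows, so $\bar\phi(u_1)$ and $\bar\phi(u_2)$ have nonpositive covariance. The variance in (ii) is thus at most $1/L+2\sqrt{L/q}\le2/L$.
\end{proof}

\subsection{Tests and arrays}
Put $v(c)=1-|c|/m^4$. For a line $\lambda$ and $b\in\Z_L$, define a function on $\Gamma_0$ by
\[
\psi_{\lambda,b}=\sum_{c\in\mathcal C}v(c)e(-cb/L)\chi_{\lambda(c)}=\chi_\kappa\,\mathcal F_L(\theta-b/L),\qquad\text{where }\chi_d=e(\theta).
\]
Its modulus depends only on $b$ and on the direction of $\lambda$. By \eqref{fejer},
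\begin{equation}\label{partition}
\frac1L\sum_{b\in\Z_L}|\psi_{\lambda,b}|=1 .
\end{equation}

A \emph{random test} consists of a random direction $d$, conditionally independent random lines $\lambda_b$ ($b\in\Z_L$) with that direction, and independent random signs $s_b$. We identify it with the function
\[
\frac1L\sum_{b\in\Z_L}s_b\psi_{\lambda_b,b}.
\]
This function has spectrum in $\Lambda_0$, and it is bounded by $1$ because the lines are parallel. Given tests $h_y$ for $y\in\Z_P$, we set $h(z,x,y)=h_y(z,x)$. Then $h$ has spectrum in $\Lambda$ and $\|h\|_\infty\le1$.
\medskip

We will also need to view functions row by row. Let $I=\{(u,x,y):x_u=0\}$ be a second copy of $\Lambda$, again with the measure $\pi$. An \emph{array} is a function $F:I\to\mathbb C$. Write $x^u$ for $x$ with its $u$-th coordinate replaced by $0$, and put
\[
\sS F(z,x,y)=\E_uF(u,x^u,y)\,e(uz/q).
\]
The map $\sS$ is a bijection from arrays onto functions with spectrum in $\Lambda$, and
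\[
\|\sS F\|_2=q^{-1/2}\|F\|_2,\qquad\|F\|_\infty\le q\|\sS F\|_\infty .
\]

Let $\widetilde F:\Lambda\to\mathbb C$ be obtained by applying the unitary discrete Fourier transform to each row of $F$. Equivalently, $\widetilde F(\gamma)=(q/\pi(\gamma))^{1/2}\,\widehat{\sS F}(\gamma)$. The map $F\mapsto\widetilde F$ preserves both the Euclidean norm and the $L_2(\pi)$-norm. Multipliers act on arrays by $\widetilde{\mu[F]}=\mu\widetilde F$, and this action commutes with $\sS$. Define the array $G$ by $h=\sqrt q\,\sS G$, so that $\widetilde G=\hat h/\sqrt\pi$.
\medskip

Finally, given a coloring of $\Z_P$ by $\Z_R$ and $u\in\{0,\dots,q-1\}$, let $Y_u$ be the set of points of color $u\bmod R$. Put $\eta_u=\one_{Y_u}-1/R$.

\begin{lemma}\label{choice}
The tests $h_y$ and the coloring can be chosen with the following properties.
\begin{enumerate}
\item $\int e^{|\widetilde G|}\,d\pi\lesssim1$ and $\pi(|\widetilde G|\le q^{-1/5})\lesssim q^{-1/5}$.
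\item $\E_u\|\sqrt P\,\hat\eta_u\|_4^4\lesssim1$.
\item Let $W\subseteq\Z_P$ with $|W|=qD$, and let $(h^{(w)})_{w\in W}$ be independent random tests. For every nonnegative function $\Theta$ of such a family,
\[
\E\,\Theta\big((h^{(w)})_{w\in W}\big)\le2\,\E_y\Theta\big((h_{y-w})_{w\in W}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all tests and colors independently at random. For $\gamma\in\Lambda_0$,
\[
\widetilde G(\gamma,\xi)=(P\pi_0(\gamma))^{-1/2}\sum_y\hat h_y(\gamma)e(-\xi y/P).
\]
The summands are independent, symmetric and of modulus at most $(|\Gamma_0|/P)^{1/2}\le1/q$. By Lemma~\ref{sampler}(i) and the independence of the signs, $\E|\widetilde G(\gamma,\xi)|^2=\E_cv(c)^2\in[1/3,1]$. So (P3) gives both bounds in (i) in expectation.

The bound in (ii) also holds in expectation, because $\sqrt P\hat\eta_u(\xi)$ is a sum of $P$ independent centered variables bounded by $P^{-1/2}$. By Markov's inequality, these three bounds hold simultaneously with probability at least $1/2$ once their constants are enlarged.
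\medskip

Each possible test has probability at least $|\Gamma_0|^{-2L}$. Each possible family indexed by $W$ therefore has probability at least $P_0^{-1/3}$. This probability is the expected proportion of $y$ for which $(h_{y-w})_{w\in W}$ equals the family. Changing one test changes the proportion by at most $qD/P$. By (P2), the proportion is less than half of its mean with probability at most $\exp(-P_0^{1/3}/(2q^2D^2))$. There are at most $P^{qD+1}\le\exp(q^7)$ choices of $W$ and of the family. Hence (iii) fails with probability less than $1/2$.
\end{proof}

\subsection{The polynomial}
Fix the choices of Lemma~\ref{choice}, and let $\beta(u,x,y)=R\,\one_{Y_u}(y)$. For $\eps\in[-1,1]^I$ put
\[
f_\eps=h+\sS(\beta\eps)=\sS\big(\sqrt q\,G+\beta\eps\big).
\]
Since $\E_u\beta(u,x^u,y)\le2$, we have $\|f_\eps\|_\infty\le3$.
\medskip

Fix an isomorphism of the frequency group $\Gamma$ with $\Z_N=\{0,\dots,N-1\}$, and use the dual isomorphism on the space side. Write $N=2s-1$, and define
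\[
\tau(n)=1-\frac{|n-s+1|}{s},\qquad T_\eps(t)=\sum_{n=0}^{N-1}\tau(n)\hat f_\eps(n)e(nt).
\]
The function $\sum_n\tau(n)e(nt)$ has modulus $\mathcal F_N$, so \eqref{fejer} gives $\|T_\eps\|_\infty\le3$. Each row of $\Lambda$ is a union of cosets of the subgroup of order $P$. These cosets are progressions with difference $N/P$, whence
\begin{equation}\label{taper}
\pi(\tau\le t)\le2t+2/P .
\end{equation}

From now on, fix $M$ with $1\le M\le\log m$. Call $A\subseteq\Lambda$ \emph{admissible for $\eps$} if
\[
\|\mu[f_\eps]\|_\infty\le M,\qquad\text{where }\mu=\tau\one_A .
\]
The values of $\mu[f_\eps]$ are the values, at the multiples of $1/N$, of the sum of the terms of $T_\eps$ with frequencies in $A$. Thus $A$ is admissible whenever this sum is bounded by $M$ on $\T$.

\section{The role of the ordering}\label{orderings}

We now choose $\eps$ so that all admissible sets are well behaved on lines.

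\subsection{There are few bounded functions with spectrum in $\Lambda$}
Our first lemma is in the spirit of the hypergraph container theorems \cite{BMS,ST}. We prove it by conditioning on random coordinates, as in \cite{Mon,RT}. The use of many disjoint edges through each point is borrowed from the theory of locally decodable codes \cite{KT}.

\begin{lemma}\label{container}
Let $\eps\mapsto F^\eps$ be a measurable family of arrays, indexed by $[-1,1]^I$, with $\|\sS F^\eps\|_\infty\le M$. Then there is a set $\Omega\subseteq[-1,1]^I$ of probability at least $\exp(-|I|/R^2)$ such that, for all $\eps,\eps'\in\Omega$,
\[
\|F^\eps-F^{\eps'}\|_1\le38M,\qquad\|F^\eps-F^{\eps'}\|_\infty\le R^3+2 .
\]
\end{lemma}

\begin{proof}
Let $\eps$ be uniform, and let $X_i$ be $F^\eps(i)$ rounded to a nearest Gaussian integer. Since $|F^\eps|\le qM$, each $X_i$ takes at most $q^3$ values. For a set $V\subseteq I$, write $X_V=(X_i)_{i\in V}$. An \emph{edge} is a set $E=\{(u,x^u,y):u\in\Z_q\}$ with $x,y$ fixed. Evaluating $\sS F^\eps$ at $z=0$ gives
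\begin{equation}\label{edge}
\Big|\sum_{i\in E}X_i\Big|\le2qM\qquad\text{for every edge }E.
\end{equation}

A point $i$ in row $u$ lies in $p_u\ge Q$ edges, and these are pairwise disjoint apart from $i$. Choosing a uniform edge and then a uniform point in it is the same as choosing $i$ according to $\pi$ and then a uniform edge through $i$.
\medskip

\emph{Step 1: approximate independence along edges.} Let $n=q^{5q}$. Let $U_1,\dots,U_n$ be independent random subsets of $I$, each containing every point independently with probability $1/(qn)$. Put $V_l=U_1\cup\dots\cup U_l$ and
\[
a_l=\E_{V_l}\int\HH(X_i\mid X_{V_l})\,d\pi(i).
\]
These numbers decrease and lie in $[0,3\log q]$. Hence $a_l-a_{l+1}\le3n^{-1}\log q$ for some $0\le l<n$.

Fix $i$. The probability that $U_{l+1}$ contains $E\setminus\{i\}$ for no edge $E\ni i$ is at most $\exp(-Q(qn)^{-q})\le1/n$. If there are such edges, select one uniformly. By symmetry and disjointness, the selected edge is uniform among the edges through $i$, and it is independent of $V_l$. Therefore
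\[
a_{l+1}\le\E_{V_l}\E_E\,\E_{i\in E}\HH(X_i\mid X_{V_l},X_{E\setminus\{i\}})+3n^{-1}\log q .
\]
By the upper bound in (P4),
\[
\E_{V_l}\E_E\Big(\sum_{i\in E}\HH(X_i\mid X_{V_l})-\HH(X_E\mid X_{V_l})\Big)\le6qn^{-1}\log q .
\]
We also have $\E\,\pi(V_l)\le1/q$. By Markov's inequality, we can fix a set $V$ with $\pi(V)\le3/q$ for which the last average over $E$ is at most $18qn^{-1}\log q$.
\medskip

\emph{Step 2: popular values.} Given $X_V$, call a value of $X_i$ \emph{popular} if its conditional probability is at least $q^{-4}$. Popular values exist, and $X_i$ is unpopular with probability at most $1/q$. Let $\Delta_i\le4qM$ be the diameter of the set of popular values; it is a function of $X_V$.

Call an edge \emph{bad} if some choice of popular values at its points violates \eqref{edge}. The product of the conditional marginals gives such a choice mass at least $q^{-4q}$, whereas the conditional joint law gives it mass zero. By Step~1 and the lower bound in (P4), the expected proportion of bad edges is at most $18q^{4q+1}n^{-1}\log q\le1/q$.

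If $E$ is not bad, then maximizing and minimizing real and imaginary parts in \eqref{edge} gives $\sum_{i\in E}\Delta_i\le8qM$. Consequently,
\[
\E\int\Delta_i\,d\pi(i)\le12M .
\]

\emph{Step 3: recording the exceptions.} Put $\Xi_i=X_i$ if $i\in V$, or $X_i$ is unpopular, or $\Delta_i>R^3$. Otherwise put $\Xi_i=*$. The expected $\pi$-measure of $\{i:\Xi_i\ne*\}$ is at most $4/q+12M/R^3$, so its expected size is at most $32M|I|/R^3$. Subadditivity and concavity of entropy give
\[
\HH(\Xi)\lesssim|I|MR^{-3}\log q,\qquad\text{so}\qquad\HH(\Xi)\le|I|/(3R^2).
\]
Note that $\Xi$ determines $X_V$, and hence all $\Delta_i$. By two applications of Markov's inequality, some level set $\Omega$ of $\Xi$ has probability at least $e^{-3\HH(\Xi)}$ and satisfies $\int\Delta_i\,d\pi\le36M$.

On $\Omega$, each $X_i$ is either constant, or popular with $\Delta_i\le R^3$. Thus $|F^\eps(i)-F^{\eps'}(i)|\le\min(\Delta_i,R^3)+2$ for $\eps,\eps'\in\Omega$.
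\end{proof}

\subsection{Admissible multipliers have sparse kernels}
For a multiplier $\mu$ on $\Lambda$ and $w\in\Z_P$, define a multiplier on $\Lambda_0$ by
\[
K_w(\gamma)=\E_\xi\,\mu(\gamma,\xi)e(\xi w/P).
\]
Then $\mu[h](\cdot,y)=\sum_wK_w[h_{y-w}]$. Given sets $W_u\subseteq\Z_P$, the \emph{truncation} $\mu'$ of $\mu$ is the multiplier whose kernels are $K'_w(u,k)=K_w(u,k)\one_{W_u}(w)$.

\begin{proposition}\label{sparse}
There is $\eps^0\in[-1,1]^I$ with the following property. Whenever $A$ is admissible for $\eps^0$ and $\mu=\tau\one_A$, there are sets $W_u$ with $|W_u|\le D$ for which $\|\mu-\mu'\|_2\le L^{-2}$.
\end{proposition}

\begin{proof}
For $A\subseteq\Lambda$ and $\mu=\tau\one_A$, let $\Psi(A)=\E_\eps\|\mu[\beta\eps]\|_1$, where $\eps$ is uniform and the norm is that of arrays.
\medskip

\emph{Step 1: there is $\eps^0$ such that $\Psi(A)\lesssim M$ for all $A$ admissible for $\eps^0$.} For each $\eps$, let $A^\eps$ maximize $\Psi$ among the sets admissible for $\eps$, with ties broken by a fixed rule. The empty set is always admissible, so $A^\eps$ exists, and it depends measurably on $\eps$. Apply Lemma~\ref{container} to
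\[
F^\eps=(\tau\one_{A^\eps})\big[\sqrt q\,G+\beta\eps\big],
\]
and fix $\eps^0\in\Omega$. Write $A^0,\mu^0,F^0$ for the associated set, multiplier and array. It is enough to bound $\Psi(A^0)$.

For $\eps$ in the cube, define the arrays
\[
g=\mu^0[\beta\eps],\qquad\nu=g/\max(1,|g|).
\]
Then $|\nu|\le1$ and $\|g\|_1\le1+\re\langle g,\nu\rangle$. The array $\nu$ is an odd function of $\eps$, so $\E\nu=0$. It is also $R$-Lipschitz in $\eps$ for the Euclidean norms, and hence so is each coefficient $\widetilde\nu(\gamma)$. By (P1),
\begin{equation}\label{flat}
\E\|\widetilde\nu\|_4\lesssim R .
\end{equation}

Let $\eps^1\in\Omega$ be arbitrary, with associated $A^1,\mu^1,F^1$, and put
\[
Z=(\mu^1-\mu^0)\big[\sqrt q\,G+\beta\eps^1\big]=F^1-F^0-\mu^0[\beta(\eps^1-\eps^0)].
\]
The second expression gives $\|Z\|_2\le2R^3$. The first then gives $\sqrt q\,\|(\mu^1-\mu^0)\widetilde G\|_2\le3R^3$. By \eqref{taper} and Lemma~\ref{choice}(i), we have $\tau|\widetilde G|\ge q^{-2/5}$ outside a set of measure $\lesssim q^{-1/5}$. Since $|\mu^1-\mu^0|=\tau$ on $A^0\triangle A^1$, it follows that
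\[
\pi(A^0\triangle A^1)\lesssim R^6q^{-1/5}.
\]
The function $\widetilde Z$ is supported on $A^0\triangle A^1$. H\"older's inequality and $q\ge R^{120}$ therefore yield
\[
|\langle Z,\nu\rangle|\le\|Z\|_2\,\pi(A^0\triangle A^1)^{1/4}\|\widetilde\nu\|_4\lesssim R^{-1}\|\widetilde\nu\|_4 .
\]

We have the identity
\[
g=(F^1-F^0)-Z+\mu^0[\beta\eps^0]+\mu^0[\beta(\eps-\eps^1)].
\]
Pair it with $\nu$ and take the infimum over $\eps^1\in\Omega$. With $C$ absolute, we get
\[
\re\langle g,\nu\rangle\le38M+CR^{-1}\|\widetilde\nu\|_4+\re\langle\mu^0[\beta\eps^0],\nu\rangle+R\inf_{\eps^1\in\Omega}\|\eps-\eps^1\|_2 .
\]
Now take expectations in $\eps$. The second term is controlled by \eqref{flat}, and the third has mean zero. For the last term, apply (P1) to the Euclidean distance from $\Omega$. This distance vanishes with probability at least $\exp(-|I|/R^2)$, so its mean is $\lesssim|I|^{1/2}/R$. The mean $L_2(\pi)$-distance is thus $\lesssim1/R$. We conclude that $\Psi(A^0)\lesssim M$.
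\medskip

\emph{Step 2: truncation.} Let $A$ be admissible for $\eps^0$. Let $\theta_u(w)$ be the mean of $|K_w|^2$ on row $u$, so that $\sum_w\theta_u(w)\le1$. Define
\[
W_u=\{w:\theta_u(w)>1/D\},\qquad t_u=\theta_u\one_{W_u^c},\qquad r_u=\sum_wt_u(w).
\]
Then $|W_u|\le D$ and $\|\mu-\mu'\|_2^2=\E_ur_u$. Write $(t*\phi)(y)=\sum_wt(w)\phi(y-w)$.

The value $\mu[\beta\eps](u,x,y)$ is a linear form in $\eps$, and the squared moduli of its coefficients sum to $R^2(\theta_u*\one_{Y_u})(y)$. Khintchine's inequality gives
\[
\Psi(A)\gtrsim R\,\E_{u,y}(t_u*\one_{Y_u})^{1/2}(y)\ge R^{1/2}\,\E_ur_u^{1/2}-R\,\E_u\|t_u*\eta_u\|_2^{1/2}.
\]
The function $\xi\mapsto\sum_wt_u(w)e(-\xi w/P)$ is bounded by $1$ and has mean square at most $1/D$. Its $L_4$-norm is therefore at most $D^{-1/4}$. By Parseval and H\"older,
\[
\|t_u*\eta_u\|_2\le D^{-1/4}\|\sqrt P\,\hat\eta_u\|_4 .
\]
Lemma~\ref{choice}(ii) and $D=R^8$ now show that $R\,\E_u\|t_u*\eta_u\|_2^{1/2}\lesssim1$. By Step~1,
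\[
\E_ur_u\le\E_ur_u^{1/2}\lesssim MR^{-1/2}=ML^{-5},
\]
and so $\E_ur_u\le L^{-4}$.
\end{proof}

\subsection{Admissible multipliers are bounded on lines}
For a multiplier $\mu$ on $\Lambda$ and a line $\lambda$, define a function on $\Z_L\times\Z_P$ by
\[
\mu_\lambda(c,\xi)=v(c)^2\mu(\lambda(c),\xi).
\]

\begin{proposition}\label{lines}
If $A$ is admissible for $\eps^0$ and $\mu=\tau\one_A$, then $\E_\lambda\Phi(\mu_\lambda)\lesssim M$, where $\lambda$ is a random line.
\end{proposition}

\begin{proof}
Take $W_u$ and $\mu'$ from Proposition~\ref{sparse}. By \eqref{Phi} and Lemma~\ref{sampler}(i), it suffices to prove the bound for $\mu'$.
\medskip

\emph{Step 1: passing to independent tests.} Since $\sum_w|K_w(\gamma)|^2\le1$, we have $|\mu'|\le D^{1/2}=R^4$. Splitting according to whether $|\widetilde G|\le L$, and using Lemma~\ref{choice}(i), we obtain
\begin{align*}
\|\mu[f_{\eps^0}]-\mu'[h]\|_2&\le Rq^{-1/2}+\|(\mu-\mu')\widetilde G\|_2\\
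&\le Rq^{-1/2}+L^{-1}+2R^4\big\|\widetilde G\one_{\{|\widetilde G|>L\}}\big\|_2\le2/L .
\end{align*}
Let $\mathcal K$ be the set of functions on $\Gamma_0$ with spectrum in $\Lambda_0$ and uniform norm at most $M$. By admissibility, $\mu[f_{\eps^0}](\cdot,y)\in\mathcal K$ for every $y$.

Choose $W\supseteq\bigcup_uW_u$ with $|W|=qD$. Let $h^{(w)}$, $w\in W$, be independent random tests, with lines $\lambda_{w,b}$ and signs $s_{w,b}$. Put
\[
g=\sum_{w\in W}K'_w[h^{(w)}].
\]
Apply Lemma~\ref{choice}(iii) to the squared $L_2$-distance from $\mathcal K$. It provides a random $F\in\mathcal K$ with
\begin{equation}\label{near}
\E\|g-F\|_2^2\le8/L^2 .
\end{equation}

\emph{Step 2: a dual function.} For a line $\lambda$, $a\in\Z_L$ and $w\in\Z_P$, put
\[
\ell_\lambda(a,w)=\E_c\,v(c)^2K'_w(\lambda(c))e(ca/L),\qquad\alpha_\lambda=\frac{\ell_\lambda}{\max(1/m,|\ell_\lambda|)} .
\]
Thus $\ell_\lambda$ is the inverse Fourier transform of $\mu'_\lambda$, and
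\[
|\alpha_\lambda|\le1,\qquad\sum_{a,w}|\alpha_\lambda(a,w)|^2\le m^2,\qquad\sum_{a,w}\ell_\lambda(a,w)\overline{\alpha_\lambda(a,w)}=\Phi(\mu'_\lambda).
\]
With $\lambda=\lambda_{w,b}$, define
\[
\phi_{w,b}=\frac{s_{w,b}}L\sum_{a\in\Z_L}\alpha_\lambda(a,w)\psi_{\lambda,b+a},\qquad\phi=\sum_{w\in W}\sum_{b\in\Z_L}\phi_{w,b}.
\]
The function $\phi_{w,b}$ has its spectrum on the line $\lambda_{w,b}$, and $|\phi_{w,b}|\le1$ by \eqref{partition}. Orthogonality of characters gives
\[
\langle K'_w[\psi_{\lambda,b}],\psi_{\lambda,b+a}\rangle=L\,\ell_\lambda(a,w),\qquad\|\phi_{w,b}\|_2^2\le\frac1L\sum_a|\alpha_\lambda(a,w)|^2 .
\]
Averaging over the signs removes all cross terms, and each $\lambda_{w,b}$ is a random line. Hence
\begin{equation}\label{dual}
\E\langle g,\phi\rangle=\E_\lambda\Phi(\mu'_\lambda),\qquad\E\|\phi\|_2^2\le m^2 .
\end{equation}

\emph{Step 3: the relevant lines are in general position.} Put $W(\lambda)=\bigcup_{u\in J(\lambda)}W_u$, so that $|W(\lambda)|\le LD$. Call $(w,b)$ \emph{active} if $w\in W(\lambda_{w,b})$. Only active pairs contribute to $\phi$.

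Two lines $\lambda,\lambda'$, taken from the same test or from independent tests, meet a common row with probability at most $L^2/q$. Consider the expected number of pairs of distinct active lines which meet a common row. Summing first over the shifts, the pairs with $w\ne w'$ contribute at most
\[
L^2\,\E\big[|W(\lambda)|\,|W(\lambda')|\,\one_{\{J(\lambda)\cap J(\lambda')\ne\emptyset\}}\big]\le L^6D^2/q .
\]
In the same way, the pairs with $w=w'$ contribute at most $L^5D/q$. So with probability at least $1-q^{-1/2}$, the active lines $\lambda_1,\dots,\lambda_n$ have pairwise disjoint sets $J(\lambda_l)$. In that case $n\le q$.

Condition on all directions and on all sets of rows met by the lines, and suppose that this disjointness holds. These data determine which lines are active. Consider a signed sum $\sum\pm\lambda_l(c_l)$ over two or more distinct active lines, and let $j\in\Z_q$. At least one of these lines has $j\notin J(\lambda_l)$. The $j$-th coordinate of its base point is uniform and independent of the other base points. Hence coordinate $j$ of the signed sum vanishes with probability at most $1/Q$.

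There are at most $(2L+1)^q$ such sums, and $q(2L+1)^q/Q\le q^{-1/2}$. We have thus found an event $\mathcal G$, of probability at least $1-2q^{-1/2}$, on which none of these sums lies in $\Lambda_0$. In particular, none of them is zero.
\medskip

\emph{Step 4: a Riesz product.} On $\mathcal G$, let $\phi_1,\dots,\phi_n$ be the active functions $\phi_{w,b}$. For $\zeta$ uniform on the unit circle, form
\[
\Pi_\zeta=\prod_{l=1}^n\big(1+\re(\zeta\phi_l)\big)\ge0 .
\]
In its expansion, each term with two or more factors has mean zero and is orthogonal to all functions with spectrum in $\Lambda_0$. Therefore
\[
\E_\zeta\int\Pi_\zeta=1,\qquad\E_\zeta\,\zeta\int F\,\Pi_\zeta=\tfrac12\langle F,\phi\rangle .
\]
It follows that $|\langle F,\phi\rangle|\le2M$ on $\mathcal G$. Outside $\mathcal G$ we use $|\langle F,\phi\rangle|\le M\|\phi\|_2$. Combining these bounds with \eqref{near} and \eqref{dual} gives
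\[
\E_\lambda\Phi(\mu'_\lambda)\le2M+Mm\,\PP(\mathcal G^c)^{1/2}+\sqrt8\,m/L\le2M+1 .\qedhere
\]
\end{proof}

\subsection{Every ordering has a large partial sum}
It remains to apply Lemma~\ref{bochkarev} on a typical line.

\begin{proof}[Proof of the lower bound in Theorem~\ref{finite}]
Suppose that the terms of $T_{\eps^0}$ can be ordered with all partial sums bounded by $M$. Then every initial segment of the induced ordering of $\Lambda$ is admissible. Choose initial segments
\[
\emptyset=A_0\subseteq A_1\subseteq\dots\subseteq A_m=\Lambda,\qquad\pi(A_j\setminus A_{j-1})\le2/m,
\]
and put $\mu_j=\tau\one_{A_j}$.

Apply Lemma~\ref{sampler} and Chebyshev's inequality to the $m$ functions $\gamma\mapsto\E_\xi\one_{A_j\setminus A_{j-1}}(\gamma,\xi)$. With probability at least $1-2m^3/L\ge1-2/m$, a random line satisfies
\[
\E_{c,\xi}\big((\mu_j)_\lambda-(\mu_{j-1})_\lambda\big)\le3/m\qquad(1\le j\le m).
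\]
Lemma~\ref{bochkarev} applies to every such line. The increments have disjoint supports, so
\[
V(\lambda):=\sum_{j=1}^m\|(\mu_j)_\lambda-(\mu_{j-1})_\lambda\|_2^2=\E_{c,\xi}\,v(c)^4\tau(\lambda(c),\xi)^2 .
\]
We have $V(\lambda)\le1$, and $\E_\lambda V(\lambda)\gtrsim1$ by Lemma~\ref{sampler}(i) and \eqref{taper}. The exceptional lines therefore contribute at most half of $\E_\lambda V(\lambda)$. Averaging Lemma~\ref{bochkarev} over the other lines and using Proposition~\ref{lines}, we get
\[
\log m\lesssim\max_j\E_\lambda\Phi((\mu_j)_\lambda)\lesssim M .
\]

Thus $\log m\le C_0M$ for an absolute constant $C_0\ge1$. For $M=(2C_0)^{-1}\log m$ this is false, so no such ordering exists. Since $\|T_{\eps^0}\|_\infty\le3$, we have $\rho(N)\ge(6C_0)^{-1}\log m$. Finally, $\rho$ is nondecreasing and at least $1$. By \eqref{size}, for any large $N'$ we may take $m=\lfloor(\log N')^{1/25000}\rfloor$, which gives $\rho(N')\gtrsim\log\log N'$.
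\end{proof}

\section{From polynomials to continuous functions}\label{gluing}

We conclude by placing extremal polynomials in widely separated frequency bands.

\begin{lemma}\label{glue}
Let $a_j>0$ and $b_j\in\mathbb N$ satisfy
\[
a_j\to0,\qquad a_jb_j\to\infty,\qquad\inf_ja_j\,\rho\big(\lfloor\sqrt{b_j}\rfloor\big)>0 .
\]
After passing to a subsequence, there is $f\in C(\T)$ with
\begin{equation}\label{modulus}
\omega_f(\delta)\lesssim a_jb_j\delta+a_{j+1}\qquad(j\ge1,\ \delta>0),
\end{equation}
such that every rearrangement of its Fourier series diverges outside a meager set. The same holds if the exponentials are permuted individually.
\end{lemma}

\begin{proof}
We may assume that $a_{j+1}\le a_j/2$, $a_{j+1}b_{j+1}\ge2a_jb_j$ and $b_{j+1}\ge8b_j$. Put $n_j=\lfloor\sqrt{b_j}\rfloor$. By compactness, there is a polynomial $T_j$ of norm one which is extremal for $\rho(n_j)$. Define
\[
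U_j(t)=e(b_jt)T_j(n_jt),\qquad f=\sum_ja_j\re U_j .
\]
The spectrum of $U_j$ lies in $[b_j,2b_j)$. Bernstein's inequality for the first $j$ terms, together with the trivial bound for the rest, gives \eqref{modulus}.
\medskip

Suppose that the partial sums $S_n$ of some rearrangement converge on a nonmeager set, and let $\epsilon>0$. This set is covered by the closed sets
\[
\{t:|S_n(t)-S_l(t)|\le\epsilon\text{ for all }n\ge l\},\qquad l\ge1 .
\]
One of them, with index $l$ say, contains an interval $J$.

For large $j$, no frequency of $U_j$ occurs in $S_l$. The rearrangement induces an ordering of the terms of $T_j$. Hence there is $n\ge l$ for which the part $V$ of $S_n-S_l$ with frequencies in $[b_j,2b_j)$ satisfies
\[
\|V\|_\infty\ge\tfrac12a_j\rho(n_j)\ge c_0>0,
\]
with $c_0$ independent of $j$ and $\epsilon$. The function $|V|$ has period $1/n_j$. For large $j$, it therefore attains its maximum at a point $t_0$ in the middle third of $J$.

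Fix a Schwartz function $\psi$ on $\mathbb R$ whose Fourier transform equals $1$ on $[1,2]$ and is supported in $(1/2,4)$. Then
\[
V(t_0)=\int_{\mathbb R}(S_n-S_l)(t_0-s)\,b_j\psi(b_js)\,ds .
\]
The range $|s|\le|J|/3$ contributes at most $\epsilon\|\psi\|_1$. Since $\|S_n-S_l\|_{L_1(\T)}\le\|f\|_2$ and $\psi$ decays rapidly, the remaining contribution tends to zero as $j\to\infty$, uniformly in $n$. Thus $c_0\le\epsilon\|\psi\|_1$, which is false for small $\epsilon$. The argument applies to both kinds of rearrangement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The implication (i)$\Rightarrow$(ii) is Theorem~\ref{konyagin}. The implications (ii)$\Rightarrow$(iv)$\Rightarrow$(v) are immediate, and (ii)$\Rightarrow$(iii)$\Rightarrow$(v) was noted in Section~\ref{background}.
\medskip

Suppose that (i) fails. Then there are $c>0$ and integers $b_j\to\infty$ with $\omega(1/b_j)\ge ca_j$, where $a_j=1/\log\log b_j$. By the lower bound in Theorem~\ref{finite}, Lemma~\ref{glue} applies and gives a function $f$.

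Let $1/b_{j+1}\le\delta\le1/b_j$. Monotonicity gives $\omega(1/b_{j+1})\le\omega(\delta)$, and subadditivity gives $b_j\delta\,\omega(1/b_j)\le2\omega(\delta)$. By \eqref{modulus}, $f\in H^\omega$. Hence (v) fails.
\end{proof}

\begin{remark}
For completeness, we note how Theorem~\ref{konyagin} gives the upper bound in Theorem~\ref{finite}. Suppose that $\rho(n_j)/\log\log n_j\to\infty$. Since $\rho(n)\le\sqrt n$, Lemma~\ref{glue} applies with $b_j=n_j^2$ and $a_j=1/\rho(n_j)$. The function $\delta\log\log(1/\delta)$ is increasing near $0$. So for $1/b_{j+1}\le\delta\le1/b_j$, \eqref{modulus} gives
\[
\omega_f(\delta)\log\log(1/\delta)\lesssim a_j\log\log b_j+a_{j+1}\log\log b_{j+1}\longrightarrow0 .
\]
This contradicts Theorem~\ref{konyagin}.
\end{remark}

\begin{remark}
Theorem~\ref{finite} measures a polynomial by its degree. The lower bound $c\log\log N$ holds a fortiori for polynomials with $N$ terms and unrestricted frequencies. We do not know whether it is still sharp in that setting.
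\end{remark}

\begin{thebibliography}{99}

\bibitem{BMS} J.~Balogh, R.~Morris and W.~Samotij, \emph{Independent sets in hypergraphs}, J. Amer. Math. Soc. 28 (2015), 669--709.

\bibitem{BFOT} P.~M.~Bern\'a, D.~Freeman, T.~Oikhberg and M.~A.~Taylor, \emph{Maximal inequalities, frames and greedy algorithms}, arXiv:2601.01047.

\bibitem{Boc} S.~V.~Bochkarev, \emph{A method of averaging in the theory of orthogonal series and some problems in the theory of bases}, Trudy Mat. Inst. Steklov. 146 (1978).

\bibitem{Bou} J.~Bourgain, \emph{On Kolmogorov's rearrangement problem for orthogonal systems and Garsia's conjecture}, Lecture Notes in Math. 1376, Springer, 1989, 209--250.

\bibitem{Gar} A.~M.~Garsia, \emph{Existence of almost everywhere convergent rearrangements for Fourier series of $L_2$ functions}, Ann. of Math. 79 (1964), 623--629.

\bibitem{HHP} K.~Hamm, B.~Hayes and A.~Petrosyan, \emph{An operator theoretic approach to the convergence of rearranged Fourier series}, arXiv:1809.08217.

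\bibitem{KT} J.~Katz and L.~Trevisan, \emph{On the efficiency of local decoding procedures for error-correcting codes}, Proc. 32nd ACM Symposium on Theory of Computing, 2000, 80--86.

\bibitem{Kon03} S.~V.~Konyagin, \emph{Rearrangements of trigonometric series and trigonometric polynomials}, Real Anal. Exchange 29 (2003/04), 323--334.

\bibitem{Kon08} S.~V.~Konyagin, \emph{On uniformly convergent rearrangements of trigonometric Fourier series}, J. Math. Sci. 155 (2008), 81--88.

\bibitem{Kor} T.~W.~K\"orner, \emph{Divergence of decreasing rearranged Fourier series}, Ann. of Math. 144 (1996), 167--180.

\bibitem{Led} M.~Ledoux, \emph{The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.

\bibitem{Lew} M.~Lewko, \emph{On Kolmogorov's rearrangement problem and Garsia's conjecture}, arXiv:2609.18491.

\bibitem{Mon} A.~Montanari, \emph{Estimating random variables from random sparse observations}, European Trans. Telecommun. 19 (2008), 385--403.

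\bibitem{Nie} M.~Nielsen, \emph{Divergence of decreasing rearranged Fourier series on every infinite compact abelian group}, arXiv:2609.03506.

\bibitem{Ole} A.~M.~Olevskii, \emph{Fourier Series with Respect to General Orthogonal Systems}, Springer, 1975.

\bibitem{RT} P.~Raghavendra and N.~Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. 23rd ACM--SIAM Symposium on Discrete Algorithms, 2012, 373--387.

\bibitem{Rev} Sz.~Gy.~R\'ev\'esz, \emph{Rearrangements of Fourier series}, J. Approx. Theory 60 (1990), 101--121.

\bibitem{ST} D.~Saxton and A.~Thomason, \emph{Hypergraph containers}, Invent. Math. 201 (2015), 925--992.

\bibitem{Ul} P.~L.~Ulyanov, \emph{Solved and unsolved problems in the theory of trigonometric and orthogonal series}, Russian Math. Surveys 19:1 (1964), 1--62.

\bibitem{Zyg} A.~Zygmund, \emph{Trigonometric Series}, 2nd ed., Cambridge Univ. Press, 1959.

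\end{thebibliography}

\end{document}
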